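\documentclass[reqno]{amsart}
\usepackage{amscd,amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\einfty}{E_{\infty}}
\newcommand{\hinfty}{H_{\infty}}
\newcommand{\MU}[1]{MU\langle #1\rangle}
\newcommand{\BU}[1]{BU\langle #1\rangle}
\newcommand{\cp}{\mathbb{C}P^{\infty}}
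\newcommand{\Gmh}{\widehat{\mathbb{G}}_{m}}
\newcommand{\gl}{\mathrm{gl}_{1}}
\newcommand{\iso}{\cong}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{An invariant $\hinfty$ orientation is an equivariant $\einfty$ map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ando, Hopkins, and Strickland proved that the sigma orientation $\MU{6}\to\E$ attached to a supersingular elliptic curve is an $\hinfty$ map. Let $\E$ be the Lubin-Tate spectrum of any formal group of finite height over any perfect field of characteristic $p$, and let $G$ be any finite group of automorphisms. For all $m\geq 1$, we show that every $\hinfty$ map $\MU{2m}\to\E$ whose homotopy class is fixed by $G$ comes from an $\einfty$ map $\MU{2m}\to\E^{hG}$. We count these refinements, and we determine exactly when such orientations exist. In the supersingular case, the $\einfty$ maps $\MU{6}\to\E^{hG}$ are classified by the $G$-invariant cubical structures on the special fiber.
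\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{AHS01}, Ando, Hopkins, and Strickland used the theorem of the cube to attach to each elliptic spectrum a map of ring spectra
\[
   \sigma:\MU{6}\to\E .
\]
In \cite{AHS04} they proved that $\sigma$ is $\hinfty$ when $\E$ comes from the universal deformation of a supersingular curve $C_{0}$ over a perfect field. The construction is canonical, so $\sigma$ is also fixed by the group $G$ of automorphisms of $C_{0}$. Both facts live in the homotopy category. To reach an $\einfty$ map $\MU{6}\to\E^{hG}$ from them, one must overcome the obstructions to coherent commutativity and those to coherent equivariance, and at the primes $2$ and $3$ the group $G$ has $p$-torsion. We show that the two homotopy-theoretic facts are nevertheless enough. This holds for every orientation, at every height, and for every connective cover of $BU$.

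Let $k$ be a perfect field of characteristic $p>0$, let $\Gamma$ be a formal group of height $1\leq n<\infty$ over $k$, and let $\E$ be its Lubin-Tate spectrum. Let $G$ be a finite group of automorphisms of the pair $(k,\Gamma)$, and let $G_{0}$ be the subgroup acting trivially on $k$. The automorphisms of $(\kbar,\Gamma_{\kbar})$ which lie over elements of $G$ form a profinite group $\Pi$, with
\[
    1\to G_{0}\to\Pi\to\Gal(\kbar/k^{G})\to 1 .
\]
It acts on $[\Sigma^{n+1}H\Z,\gl\E(\kbar)]\iso\Z_{p}$ by a character $\chi$, the \emph{determinant character} (see \S\ref{sec:homotopy}).

\begin{Theorem}\label{th-main}
For every $m\geq1$, the forgetful map
\begin{equation}\label{eq-forget}
   \pi_{0}\einfty(\MU{2m},\E^{hG})\to\hinfty(\MU{2m},\E)^{G}
\end{equation}
is surjective. If $n$ is odd and $3\leq n\leq 2m-3$, then its fibers are torsors for $H^{1}(\Pi,\Z_{p}(\chi))$. In all other cases it is bijective. For $m\leq3$, reduction modulo the maximal ideal identifies the target with the set of $G$-invariant $\Theta^{m}$-structures on the line bundle $\I_{\Gamma}(0)$ over $k$.
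\end{Theorem}

For $m\leq 3$, the norm condition of \cite[Proposition 6.1]{AHS04} and invariance under $G$ therefore suffice to produce an $\einfty$ map to $\E^{hG}$. We can also say when there is anything to classify.

\begin{Theorem}\label{th-exist}
For $m\geq1$ the following are equivalent.
\begin{enumerate}
\item There is a map of homotopy ring spectra $\MU{2m}\to\E^{hG}$.
\item There is an $\einfty$ map $\MU{2m}\to\E^{hG}$.
\item One of the following holds:
\begin{enumerate}
\item the order of $G_{0}$ is prime to $p$;
\item $n=1$ and $m\geq2$;
\item $n=2$, $m\geq3$, and $\chi$ is trivial.
\end{enumerate}
\end{enumerate}
\end{Theorem}

There is no loss in requiring $G_{0}$ to be finite: no orientation is fixed by infinitely many automorphisms of $\Gamma$ over $k$ (Proposition \ref{pr-finite}). In the situation of \cite{AHS04} we obtain the following.

\begin{Corollary}\label{co-sigma}
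Let $C_{0}$ be a supersingular elliptic curve over a perfect field $k$, let $\Gamma=\widehat{C}_{0}$, and let $G$ be a finite group of automorphisms of $(k,C_{0})$. Then homotopy classes of $\einfty$ maps $\MU{6}\to\E^{hG}$ correspond bijectively to $G$-invariant cubical structures on $\I_{\Gamma}(0)$. Exactly one of them refines the sigma orientation.
\end{Corollary}

Here is what was known. For $G=1$ and $m=1$, the $\hinfty$ orientations were classified by Ando \cite{Ando} and Zhu \cite{Zhu}. Hopkins and Lawson \cite{HLa} set up an obstruction theory for refining them. At heights $n\leq2$, Senger \cite{Senger} proved that they refine uniquely to $\einfty$ maps, following work of Balderrama \cite{Bal} on the periodic case. Burklund, Schlank, and Yuan \cite{BSY} proved that at every height some $\einfty$ map $MU\to\E$ exists when $k$ is algebraically closed. For the sigma orientation itself, the existence of an equivariant $\einfty$ refinement follows from the string orientation of Ando, Hopkins, and Rezk \cite{AHR}, which is built from congruences for Eisenstein series; their methods also give uniqueness results at height $2$ (compare \cite[\S3]{Senger}). Our argument uses no modular forms, and it realizes all invariant cubical structures. Negative results in the direction of Theorem \ref{th-exist} are due to Hovey \cite{Hovey}, at height $p-1$ for $p>3$, and to Hui and Luecke \cite{HuiL}, for the connective covers of $BO$ at $p=2$.

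In Part \ref{part:maps} we study maps to $\E$ without the group $G$. Let $\K=\E/\mm$ be the periodic Morava $K$-theory.

\begin{Theorem}[\ref{th-cofree}]\label{th-cofree-intro}
For every $\hinfty$ ring spectrum $A$, reduction modulo $\mm$ is a bijection from $\hinfty(A,\E)$ to the set of maps of graded $\K_{*}$-algebras $\K_{*}A\to\K_{*}$.
\end{Theorem}

When $\K_{*}A$ is even, this follows from the cofreeness theorem of Rezk \cite{Rezk} and of \cite{BSY}. We deduce the general case from that theorem, the chromatic Nullstellensatz, and a fact about bar spectral sequences proved in the Appendix. The same argument shows that over an algebraically closed field the $\hinfty$ and $\einfty$ orientations coincide.

Part \ref{part:theta} treats the action of $G$. The homotopy groups of the space of $\einfty$ orientations of $\E(\kbar)$ are built from $\Z_{p}(\chi)$ and $U=1+x\kbar[\![x]\!]$, where $x$ is a coordinate on $\Gamma$. If $p$ divides $|G_{0}|$, then $U$ has cohomology in infinitely many degrees. The main point is that $G_{0}$ is the Galois group of an extension of local fields with algebraically closed residue field, so that $\kbar(\!(x)\!)^{\times}$ is cohomologically trivial. At height $2$, an invariant cubical structure $s$ gives an equivariant homomorphism
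\[
     f\mapsto \Theta^{3}(f)/s^{\operatorname{ord}f}
\]
from $\kbar(\!(x)\!)^{\times}$ to the group of cubical structures on the trivial bundle, and we show that it is an isomorphism on $p$-primary Tate cohomology. Thus the invariant structure provided by the theorem of the cube itself forces the higher obstruction groups to vanish. In Part \ref{part:descent} we carry out the descent.

\section{Notation}

\subsection{Structured ring spectra}
We write $\einfty(A,B)$ for the space of $\einfty$ maps and $\hinfty(A,B)$ for the set of homotopy classes of $\hinfty$ maps. The free $\einfty$ ring on a spectrum $X$ is $\PP X=\bigvee_{j}D_{j}X$. An $\hinfty$ ring is an algebra for the monad $\PP$ on the homotopy category \cite{BMMS}. If $\einfty(\MU{2m},B)$ is not empty, then it is naturally a torsor for the space of maps $\Sigma^{2m}ku\to\gl B$, and a point of it gives an equivalence of $\einfty$ $B$-algebras
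\begin{equation}\label{eq-thom}
   B\wedge\MU{2m}\simeq B\wedge\Sigma^{\infty}_{+}\BU{2m};
\end{equation}
see \cite{ABGHR}.

\subsection{Lubin-Tate spectra}
A formal group of height exactly $n$ over a perfect ring has a Lubin-Tate spectrum, which is a $K(n)$-local $\einfty$ ring depending functorially on the pair \cite{GH}, \cite[\S5]{Ell2}. If $R$ is a perfect $k$-algebra, then $\E(R)$ denotes the one attached to $\Gamma_{R}$. The maximal ideal of $\pi_{0}\E$ is $\mm=(p,u_{1},\dots,u_{n-1})$, and $\pi_{0}\E(R)/\mm=R$. We fix a unit $u\in\pi_{2}\E$.

The letters $L$ and $L'$ denote algebraically closed extensions of $k$. A \emph{test ring} is the $k$-algebra $C(S,L)$ of locally constant functions from a profinite set $S$ to such a field.

We use three results of \cite{BSY}. The first is their Theorem 3.4 applied to a free algebra (see also \cite{Rezk}); the others are proved in their \S5 and \S8.

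\begin{Theorem}\label{th-bsy}
\begin{enumerate}
\item The homotopy of $L_{K(n)}(\E\wedge\PP S^{0})$ is even and pro-free, and for every perfect $k$-algebra $R$, reduction modulo $\mm$ is a bijection
\[
 \pi_{0}\E(R)=\pi_{0}\einfty(\PP S^{0},\E(R))\to
 \Hom_{k\text{-}\mathrm{alg}}\bigl(\pi_{0}L_{K(n)}(\E\wedge\PP S^{0})/\mm,R\bigr).
\]
\item Every $K(n)$-local $\einfty$ $\E$-algebra $A$ has an $\E$-algebra map to some $\E(R)$ which detects nilpotence: a map of compact $K(n)$-local $A$-modules which becomes null over $\E(R)$ is smash nilpotent. In particular, if $A\neq0$ then $A$ maps to some $\E(L)$.
\item For every $L$ there is an $\einfty$ map $MU\to\E(L)$.
\end{enumerate}
\end{Theorem}

\subsection{$\Theta^{m}$-structures}\label{sec:theta}
We follow \cite[\S13]{AHS04}. Fix a coordinate $x$ on $\Gamma$. For a $k$-algebra $R$, let $C^{m}(R)$ be the group of $\Theta^{m}$-structures on the trivial bundle over $\Gamma_{R}$. These are the symmetric series in $R[\![x_{1},\dots,x_{m}]\!]$ which equal $1$ when any variable vanishes and which, if $m\geq2$, are multiplicative $2$-cocycles on $\Gamma$ in $x_{1},x_{2}$. The formula
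\[
  (\Delta t)(x_{1},x_{2},\dots)=\frac{t(x_{1},\dots)\,t(x_{2},\dots)}{t(x_{1}+_{\Gamma}x_{2},\dots)}
\]
defines $\Delta:C^{m}\to C^{m+1}$. We put $U(R)=1+xR[\![x]\!]$ and identify it with $C^{1}(R)$ by $\Theta^{1}f=f^{-1}$, so that $\Theta^{m}=\Delta^{m-1}\Theta^{1}$ maps $U$ to $C^{m}$.

Let $\cS^{m}(R)$ be the set of $\Theta^{m}$-structures on $\I_{\Gamma}(0)$. It is a torsor for $C^{m}(R)$, and it contains $\Theta^{m}y$ for each coordinate $y$. In this way $\cS^{1}(R)$ is the set of coordinates up to scalars.

A ring map $g:\MU{2m}\to\E$ determines a $\Theta^{m}$-structure $s_{g}$ on the ideal sheaf of the origin of the universal deformation. For $m\leq3$, the $\E$-homology of $\BU{2m}$ and of $\MU{2m}$ is even and free, and by \cite{AHS01} the rings $\E_{0}\BU{2m}/\mm$ and $\E_{0}\MU{2m}/\mm$ represent $C^{m}$ and $\cS^{m}$, with the maps between connective covers inducing $\Delta$.

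\part{Maps to Lubin-Tate spectra}\label{part:maps}

\section{Points of ring spectra}\label{sec:points}

At the prime $2$, Morava $K$-theory is not commutative. We begin by choosing a product for which the failure is as simple as possible.

\begin{Lemma}\label{le-K}
The $\E$-module $\K=\E/(p,u_{1},\dots,u_{n-1})$ has a homotopy associative, unital product $\mu$ and a derivation $Q:\K\to\Sigma\K$ with $Q^{2}=0$, such that
\[
   \mu\tau=\mu\,(1+uQ\wedge Q).
\]
If $p$ is odd, we may take $Q=0$.
\end{Lemma}

\begin{proof}
Put $u_{0}=p$. By \cite[\S3]{Strickland}, each $\E/u_{i}$ has an associative, unital product $\phi_{i}$, for which the Bockstein $\beta_{i}$ is a derivation and $\phi_{i}\tau=\phi_{i}(1+c_{i}\beta_{i}\wedge\beta_{i})$ with $c_{i}\in\pi_{2}\E$. For odd $p$ one can arrange that $c_{i}=0$. Let $\mu_{0}$ be the smash product of the $\phi_{i}$; this settles the odd case.

Let $p=2$. Maps into $\K$ form a $k$-vector space, so signs play no role, the $\beta_{i}$ commute, and we may write $c_{i}=a_{i}^{2}u$ with $a_{i}\in k$. Put
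\[
   Q=\sum a_{i}\beta_{i},\qquad \mu=\mu_{0}\prod_{i<j}(1+a_{i}a_{j}u\,\beta_{i}\wedge\beta_{j}).
\]
Since the $\beta_{i}$ are commuting derivations of square zero, $\mu$ is associative and unital, $Q$ is a derivation for it, and $Q^{2}=0$. Finally
\[
  \mu\tau=\mu\prod_{i,j}(1+a_{i}a_{j}u\,\beta_{i}\wedge\beta_{j})
  =\mu\prod_{i}(1+a_{i}u\,\beta_{i}\wedge Q)=\mu\,(1+uQ\wedge Q).\qedhere
\]
\end{proof}

Let $\cV$ be the category of $\Z/2$-graded $k$-vector spaces with an odd operator $Q$ of square zero, where $Q=0$ if $p$ is odd. We let $Q$ act on tensor products as a derivation, and we use the symmetry
\[
   \tau(a\otimes b)=(-1)^{|a||b|}b\otimes a+Qb\otimes Qa .
\]
By the Lemma and the K\"unneth theorem,
\[
    H(N)=\pi_{*}(\K\wedge_{\E}N)/(u-1)
\]
is a symmetric monoidal functor from the homotopy category of $\E$-modules to $\cV$. In a commutative algebra in $\cV$, the kernel of $Q$ is central in the graded sense, and $(Qa)^{2}=0$ for homogeneous $a$.

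\begin{Definition}
Let $A$ be a homotopy commutative ring spectrum. The \emph{scheme of points} $\Pt(A)$ is the spectrum of the quotient of $H(\E\wedge A)$ by the ideal generated by the odd elements and the image of $Q$.
\end{Definition}

This quotient is an ordinary commutative $k$-algebra, and $\Pt(A)(k)$ is the set of graded $\K_{*}$-algebra maps $\K_{*}A\to\K_{*}$. The functor $\Pt$ carries smash products to products and filtered colimits of $\einfty$ rings to limits. A ring map $f:A\to\E(R)$ has a \emph{reduction} $\bar{f}\in\Pt(A)(R)$, since $H(\E(R))=R$.

Test rings are useful for the following reason.

\begin{Lemma}\label{le-lift}
Let $P'\to P$ be a homomorphism of commutative affine group schemes over $L$, let $R=C(S,L)$, and let $y\in P(R)$. If each value $y(s)$ lifts to $P'$ over some field extension, then $y$ lifts to $P'(R)$. In particular, a complex of such group schemes which is exact on $L$-points is exact on $R$-points.
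\end{Lemma}

\begin{proof}
Since $R$ embeds in the product of its residue fields, $y$ factors through the scheme-theoretic image of $P'$. So we may assume that $P=P'/N_{0}$. Consider pairs consisting of a closed subgroup $N\subseteq N_{0}$ and a lift $y_{N}\in(P'/N)(R)$ of $y$. Along a chain we have $P'/\bigcap N=\lim P'/N$, so by Zorn's Lemma some pair has no further lift.

If $N\neq0$ for this pair, choose $N'\subsetneq N$ with $N/N'$ of finite type. The fiber of $P'/N'\to P'/N$ over $y_{N}$ is an $N/N'$-torsor, and hence is finitely presented over $R$. It has an $L$-point over each $s\in S$, and this point extends over a closed and open neighborhood of $s$. Passing to a finite disjoint cover of $S$ gives a section, which is a contradiction.
\end{proof}

\section{An $\hinfty$ map is determined by its reduction}\label{sec:reduction}

In this section $\cA$ denotes either the functor $\PP$ on spectra or the functor $\Sigma^{\infty}_{+}\Omega^{\infty}$ on connective spectra. Each is a colimit-preserving functor to $\einfty$ rings. Put
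\[
   F(X,R)=\pi_{0}\einfty(\cA X,\E(R)),\qquad P(X)=\Pt(\cA X).
\]
Thus $F(X,R)$ is $[X,\E(R)]$ or $[X,\gl\E(R)]$. As $X$ is an abelian cogroup object, $P(X)$ is a commutative affine group scheme, and reduction is a homomorphism
\[
    \theta:F(X,R)\to P(X)(R).
\]

\begin{Lemma}\label{le-surj}
Every $y\in P(X)(L)$ is in the image of $\theta$ over some $L'\supseteq L$.
\end{Lemma}

\begin{proof}
We may assume that $k=L$. Let $A=L_{K(n)}(\E\wedge\cA X)$, and let $A\to\E(R)$ detect nilpotence. Suppose that an even element $a\in H(A)$ maps to zero in $R$. Multiplication by $a$ on the compact module $\K\wedge_{\E}A$ is then smash nilpotent, and so $a$ is nilpotent. Hence the image of $\spec R\to P(X)$ contains every generic point.

The automorphism $z\mapsto y-z$ of the scheme $P(X)$ permutes the generic points. It follows that for some $L'$ there are two $L'$-points of $\spec R$ whose images in $P(X)(L')$ have sum $y$. Both images are in the image of $\theta$, and so is their sum.
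\end{proof}

\begin{Lemma}\label{le-inj}
If $f\in F(X,L)$ and $\theta(f)=0$, then $f$ vanishes in $F(X,L')$ for some $L'\supseteq L$.
\end{Lemma}

\begin{proof}
Again let $k=L$. Put $A=\E\wedge\cA X$, and view $f$ and the zero element $\epsilon$ as maps $A\to\E$. By Theorem \ref{th-bsy}(2), it is enough to show that $H$ does not vanish on the pushout $\E\wedge_{A}\E$ of $f$ and $\epsilon$.

This pushout is the realization of the bar construction $B_{\bullet}(f)$, a simplicial $\einfty$ $\E$-algebra. Its skeletal filtration gives a strongly convergent spectral sequence $(T^{r}(f),d^{r}_{f})$ of algebras in $\cV$. By hypothesis $f$ and $\epsilon$ agree on $H(A)$, so
\[
    T^{2}(f)=T^{2}(\epsilon)=\Tor^{H(A)}(k,k).
\]
Since $f+\epsilon=f$, the comultiplication of $A$ induces a simplicial map
\[
   B_{\bullet}(f)\to B_{\bullet}(f)\wedge_{\E}B_{\bullet}(\epsilon).
\]
By the Eilenberg-Zilber and K\"unneth theorems, this gives maps of spectral sequences $\psi:T^{r}(f)\to T^{r}(f)\otimes T^{r}(\epsilon)$ for $r\geq2$. For $r=2$ this is the usual coproduct on $\Tor$. In particular $T^{r}(\epsilon)$ is a spectral sequence of connected bicommutative Hopf algebras in $\cV$. By Proposition \ref{pr-hopf}, on each page every element of odd total degree and filtration at least $2$ is decomposable.

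Suppose inductively that $T^{r}(f)=T^{r}(\epsilon)$, with the same product and the same $\psi$. Apply the augmentation to the first factor in
\[
   \psi d^{r}_{f}=(d^{r}_{f}\otimes1+1\otimes d^{r}_{\epsilon})\psi .
\]
We get $d^{r}_{f}=(\lambda\otimes1)\psi+d^{r}_{\epsilon}$, where $\lambda$ is the component of $d^{r}_{f}$ from filtration $r$ to filtration $0$. The functional $\lambda$ vanishes on even elements, and it vanishes on decomposables because $d_{f}^{r}$ is a derivation. Hence $\lambda=0$, and the induction continues. So the two spectral sequences agree, and $1$ is never a boundary.
\end{proof}

\begin{Proposition}\label{pr-theta}
The map $\theta:F(X,R)\to P(X)(R)$ is an isomorphism for every test ring $R$. If $\cA=\PP$, then it is also an isomorphism for $R=k$.
\end{Proposition}

\begin{proof}
Let $R=C(S,L)$, and let $X'\to X\to X''$ be a cofiber sequence. Suppose that $y\in P(X)(L)$ vanishes in $P(X')$. By the two Lemmas, over some $L'$ we have $y=\theta(f)$ with $f$ null on $X'$, so $y$ lifts to $P(X'')(L')$. Lemma \ref{le-lift} now shows that
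\[
    P(X'')(R)\to P(X)(R)\to P(X')(R)
\]
is exact. The functor $P(-)(R)$ also carries wedges to products, so it is representable, by Brown's theorem \cite[1.4.1.2]{HA}. It therefore suffices to treat the spheres $X=S^{j}$.

If $j$ is odd, then $F(S^{j},-)=0$. By Lemma \ref{le-surj} every geometric point of $P(S^{j})$ is zero, so $P(S^{j})(R)=0$ too. If $j$ is even, then $\E\wedge\PP S^{j}\simeq\E\wedge\PP S^{0}$ as $\E$-algebras, and for $\cA=\PP$ the claim is Theorem \ref{th-bsy}(1). For the other functor we have $\Sigma^{\infty}_{+}\Omega^{\infty}S^{j}\simeq\PP S^{j}$ when $j>0$, while $\Sigma^{\infty}_{+}\Omega^{\infty}S^{0}$ is obtained from $\PP S^{0}$ by inverting the generator. An element of $\pi_{0}\E(R)$ is a unit if and only if its reduction is, so the claim follows in this case as well.

Now let $\cA=\PP$. The rings $\kbar$ and $\kbar\otimes_{k}\kbar$ are test rings, and $P(X)(k)$ is the equalizer of the two maps $P(X)(\kbar)\to P(X)(\kbar\otimes_{k}\kbar)$. The $\E$-module $\E(\kbar)$ is the completion of a free module with $1$ among its basis elements, so it retracts onto $\E$. Its completed smash square over $\E$ is $\E(\kbar\otimes_{k}\kbar)$. Hence
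\[
    \E\to\E(\kbar)\rightrightarrows\E(\kbar\otimes_{k}\kbar)
\]
is a split equalizer in the homotopy category, and $F(X,k)$ is the corresponding equalizer.
\end{proof}

\begin{Theorem}\label{th-cofree}
Let $A$ be an $\hinfty$ ring spectrum, and let $R$ be $k$ or a test ring. Then reduction is a bijection
\[
    \hinfty(A,\E(R))\to\Pt(A)(R).
\]
\end{Theorem}

\begin{proof}
Let $\xi:\PP A\to A$ be the structure map, and let $\nu:\PP\PP A\to\PP A$ be the multiplication of the monad. For a map of spectra $f:X\to\E(R)$, let $\tilde{f}:\PP X\to\E(R)$ be its $\einfty$ extension. By Proposition \ref{pr-theta}, each point of $\Pt(\PP X)(R)$ is the reduction of $\tilde{f}$ for exactly one $f$. A map $f:A\to\E(R)$ is $\hinfty$ if and only if $f\xi=\tilde{f}$.

Given $\varphi\in\Pt(A)(R)$, let $f$ be the map for which $\tilde{f}$ has reduction $\varphi\xi_{*}$. An $\hinfty$ map with reduction $\varphi$ can only be $f$. Restriction along $A\to\PP A$ shows that $f$ induces $\varphi$ on $H(\E\wedge A)$. The extensions of $f\xi$ and of $\tilde{f}$ to $\PP\PP A$ are $\tilde{f}\circ\PP\xi$ and $\tilde{f}\circ\nu$. They have the same reduction, because $\xi\circ\PP\xi=\xi\circ\nu$. Therefore $f\xi=\tilde{f}$.
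\end{proof}

\begin{Corollary}\label{co-test}
If $R$ is a test ring, then
\[
   \pi_{0}\einfty(\MU{2m},\E(R))\to\hinfty(\MU{2m},\E(R))
\]
is a bijection. If $m\leq3$ and $R$ is $k$ or a test ring, then $g\mapsto s_{g}\bmod\mm$ identifies the right side with $\cS^{m}(R)$.
\end{Corollary}

\begin{proof}
Theorem \ref{th-bsy}(3) provides the equivalence \eqref{eq-thom} for $B=\E(L)$. Proposition \ref{pr-theta} then shows that reduction identifies the left side with $\Pt(\MU{2m})(R)$. Now use Theorem \ref{th-cofree} and \S\ref{sec:theta}.
\end{proof}

\part{$\Theta^{m}$-structures and automorphisms}\label{part:theta}

\section{The homotopy groups of the space of orientations}\label{sec:homotopy}

For a test ring $R$, put
\[
   F_{j}(R)=[\Sigma^{j}ku,\gl\E(R)],\qquad Z_{j}(R)=[\Sigma^{j}H\Z,\gl\E(R)].
\]
At any base point, $\pi_{t}\einfty(\MU{2m},\E(R))=F_{2m+t}(R)$ for $t\geq 1$. By Proposition \ref{pr-theta}, these functors are represented by the affine group schemes $\Pt(\Sigma^{\infty}_{+}\Omega^{\infty}\Sigma^{j}ku)$ and $\Pt(\Sigma^{\infty}_{+}K(\Z,j))$. In particular
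\[
   F_{2m}=C^{m}\quad(m=1,2,3),\qquad F_{3}=0,
\]
the latter because $\K_{*}SU$ is generated by odd classes.

Ravenel and Wilson \cite{RW} computed the Morava $K$-theory of $K(\Z,j)$; see \cite[\S2]{HLu} for a treatment which includes $p=2$. For $j\geq1$, their result says that the associated group scheme has a single geometric point unless $j=n+1$, and that for $j=n+1$ it becomes the constant profinite group $\Z_{p}$ over $\kbar$. So for $j\geq1$ the only non-zero $Z_{j}$ is
\[
    Z=Z_{n+1},
\]
and $Z(C(S,L))$ is the group of continuous maps $S\to\Z_{p}$. The character $\chi$ is defined by the action of $\Pi$ on $Z(\kbar)$.

\begin{Proposition}\label{pr-groups}
Let $j\geq2$. The following hold on test rings, naturally in the pair $(R,\Gamma_{R})$.
\begin{enumerate}
\item If $n=1$, then $F_{j}=0$ for odd $j$, and $F_{j}=C^{2}=U/Z$ for even $j\geq4$. Here $Z\subset U$ is the group of homomorphisms $\Gamma\to\Gmh$.
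\item If $n\geq2$, then there is a short exact sequence
\[
    0\to F_{j}'\to F_{j}\to F_{j}''\to0,
\]
where $F_{j}'$ is $U$ for even $j$ and zero otherwise, and $F_{j}''$ is $Z$ if $j\geq n+4$ and $j\equiv n\bmod2$, and zero otherwise. If $n=2$, then $F_{j}=C^{3}$ for even $j\geq6$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The cofiber sequence $\Sigma^{2}ku\to ku\to H\Z$ gives exact sequences
\begin{equation}\label{eq-bott}
    Z_{j}\to F_{j}\to F_{j+2}\to Z_{j-1}\to F_{j-1}.
\end{equation}
Given $F_{2}=U$ and $F_{3}=0$, all that remains is to identify $\alpha:Z\to F_{n+1}$.

If $n=1$, then $\alpha$ is induced by the determinant $BU\to\cp$, and it is the inclusion of $\Hom(\Gamma,\Gmh)$ in $U$. This gives (1).

For (2) we must show that $\alpha=0$. By \eqref{eq-bott}, the map $F_{j}\to F_{j+2}$ is bijective for $2\leq j\leq n$. If $n$ is even, then $F_{n+1}=F_{3}=0$. If $n$ is odd, then $F_{n+1}=U$, and it suffices to show that $U\to F_{2m}$ is injective for every $m$. We may do so over a field. Restriction along the map $(\cp)^{m}\to\BU{2m}$ sends the image of $f\in U$ to $\Theta^{m}f$. If $\Delta t=1$, then $t$, as a function of its first variable, is a homomorphism $\Gamma\to\Gmh$ over an integral domain. Since $n\geq2$, this forces $t=1$. So $\Theta^{m}$ is injective.
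\end{proof}

\section{A necessary condition for an invariant orientation}

\begin{Proposition}\label{pr-coord}
If $m\leq n$ or $n\geq3$, then every element of $\cS^{m}(L)$ is $\Theta^{m}y$ for a coordinate $y$, which is unique up to a scalar.
\end{Proposition}

\begin{proof}
We must show that $C^{1}(L)\to C^{m}(L)$ is bijective. For $m\leq3$ this is contained in Proposition \ref{pr-groups}. So let $n\geq3$ and $m\geq4$. We saw above that $\Delta$ is injective, and by induction it is enough to show that each $s\in C^{m}(L)$ lies in $\Delta C^{m-1}(L)$.

The homomorphisms $C^{1}\to C^{2}\to C^{3}$ are bijective on all geometric points. On perfections they are surjective monomorphisms of reduced affine group schemes, and hence isomorphisms. So they are bijective on all perfect rings.

Let $B=L[\![x_{3},\dots,x_{m}]\!]$ and $B'=L[\![x_{4},\dots,x_{m}]\!]$. As a series in $x_{1},x_{2}$, the structure $s$ belongs to $C^{2}(B)$. Hence $s=\Delta t$ for a unique $t\in1+x_{1}B^{\mathrm{perf}}[\![x_{1}]\!]$, and by uniqueness $t$ is symmetric in $x_{3},\dots,x_{m}$. As a series in $x_{1},x_{2},x_{3}$, the structure $s$ belongs to $C^{3}(B')$. Hence $s=\Delta t'$ with $t'(x_{1},x_{3})\in C^{2}(B'^{\,\mathrm{perf}})$. Uniqueness over the perfection of $B'^{\,\mathrm{perf}}[\![x_{3}]\!]$ gives $t=t'$.

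It follows that only integral powers of $x_{3}$ occur in $t$, and by symmetry the same holds for $x_{4},\dots,x_{m}$. Thus $t\in L[\![x_{1},x_{3},\dots,x_{m}]\!]$. It is a symmetric normalized cocycle in $x_{1},x_{3}$, and it is symmetric in $x_{3},\dots,x_{m}$. So $t\in C^{m-1}(L)$.
\end{proof}

\begin{Corollary}\label{co-wild}
An automorphism of $\Gamma_{L}$ of order $p$ fixes no element of $\cS^{1}(L)$. If it fixes an element of $\cS^{m}(L)$, then $n\leq2$ and $m>n$.
\end{Corollary}

\begin{proof}
If the automorphism multiplies a coordinate by a scalar, then the scalar is a $p$-th root of unity in $L$, and so the automorphism is the identity. The second statement follows from the first and the Proposition.
\end{proof}

The next result is not needed for the proofs of the main theorems, but it explains their hypotheses.

\begin{Proposition}\label{pr-finite}
For any $n$ and $m$, the stabilizer in $\Aut(\Gamma_{L})$ of an element $s\in\cS^{m}(L)$ is finite.
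\end{Proposition}

\begin{proof}
The group $\Aut(\Gamma_{L})$ is profinite. An infinite stabilizer would therefore contain elements $1+a$, where
\[
   a(x)\equiv cx^{q}\bmod x^{2q},\qquad c\neq0,
\]
with $q$ an arbitrarily large power of $p$. These elements act trivially on the cotangent space at the origin. After trivializing that space, we may regard $s$ as an invariant quotient $f/h$ of power series in $x_{1},\dots,x_{m}$, with a simple pole along $x_{1}=0$.

Let $\partial_{i}$ be the invariant derivation in $x_{i}$, and put $w_{i}=h\partial_{i}f-f\partial_{i}h$. Invariance and Taylor's formula show that $\sum w_{i}x_{i}^{q}$ has no terms of degree less than $2q$. In that range the summands have no monomials in common, so $w_{1}$ has no terms of degree less than $q$. Thus $w_{1}=0$, which is incompatible with the simple pole.
\end{proof}

\section{The group of cubical structures is cohomologically trivial}\label{sec:trivial}

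In this section we work over $\kbar$, and we write $U$, $Z$, $C^{m}$, and $\cS^{m}$ for the sets of $\kbar$-points. We suppose that a Sylow $p$-subgroup $G_{p}$ of $G_{0}$ is non-trivial.

Put $\widetilde{U}=\kbar(\!(x)\!)^{\times}/\kbar^{\times}$. The order of vanishing gives an exact sequence
\begin{equation}\label{eq-ord}
    0\to U\to\widetilde{U}\to\Z\to0,
\end{equation}
in which the fiber over $1$ is $\cS^{1}$.

\begin{Lemma}\label{le-local}
The Tate cohomology $\widehat{H}^{*}(G_{p},\widetilde{U})$ vanishes. Hence the boundary maps $\widehat{H}^{i}(G_{p},\Z)\to\widehat{H}^{i+1}(G_{p},U)$ are isomorphisms.
\end{Lemma}

\begin{proof}
The group $G_{p}$ acts faithfully on $\kbar(\!(x)\!)$, and the fixed field is complete with residue field $\kbar$. For a finite Galois extension of a complete discretely valued field with algebraically closed residue field, the multiplicative group is cohomologically trivial \cite[X, \S7]{SerreLF}. The group $\kbar^{\times}$ is uniquely $p$-divisible.
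\end{proof}

\begin{Lemma}\label{le-curve}
If $n=2$, then $G_{p}$ fixes an element of $\cS^{3}$.
\end{Lemma}

\begin{proof}
The group $G_{p}$ lies in the quaternion division algebra $D=\operatorname{End}(\Gamma_{\kbar})\otimes\Q$ over $\Q_{p}$. Its abelian subgroups lie in quadratic extensions of $\Q_{p}$, so they are cyclic of order at most $4$. Therefore $G_{p}$ is cyclic of order $2$, $3$, or $4$, or is the quaternion group of order $8$, and $p$ is $2$ or $3$.

Let $C$ be the supersingular curve over $\kbar$, and identify $\widehat{C}$ with $\Gamma_{\kbar}$. In each case $\Aut(C)$ contains a subgroup $G'$ isomorphic to $G_{p}$. The algebra $\Q_{p}[G_{p}]$ has only one simple factor in which $G_{p}$ embeds, so the Skolem-Noether theorem gives $G_{p}=dG'd^{-1}$ for some non-zero endomorphism $d$ of $\widehat{C}$. The kernel of $d$ is the kernel of a power of Frobenius, so $G'$ acts on the elliptic curve $C/\ker d$. The map $d$ identifies the formal group of this curve with $\Gamma_{\kbar}$, and it carries $G'$ to $G_{p}$. The cubical structure on $\I(0)$ over an elliptic curve is unique \cite[\S15]{AHS04}, and so is invariant.
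\end{proof}

For $n=2$, Proposition \ref{pr-groups} gives an exact sequence
\begin{equation}\label{eq-C3}
    0\to U\xrightarrow{\Theta^{3}}C^{3}\to Z\to0 .
\end{equation}
For $s\in\cS^{3}$, let $e(s)\in Z$ be the image of $\Theta^{3}x/s$. It does not depend on the coordinate $x$, so $e:\cS^{3}\to Z$ is $\Pi$-equivariant. The fiber over zero is $\cS^{1}$. By Corollary \ref{co-wild},
\begin{equation}\label{eq-e}
   e(s)\neq0\quad\text{if $s$ is fixed by $G_{p}$.}
\end{equation}

\begin{Proposition}\label{pr-trivial}
If $n\leq2$, then $H^{i}(G_{0},C^{n+1})=0$ for all $i>0$. If $n=1$, then in addition $U^{G_{0}}\to(C^{2})^{G_{0}}$ is an isomorphism.
\end{Proposition}

\begin{proof}
The group $C^{n+1}$ is a $\Z_{(p)}$-module, so for the vanishing it is enough to consider $G_{p}$.

Let $n=2$, and let $s\in\cS^{3}$ be fixed by $G_{p}$. The homomorphism $f\mapsto\Theta^{3}f/s^{\operatorname{ord}f}$ gives an equivariant map of exact sequences
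\[
\begin{CD}
0@>>>U@>>>\widetilde{U}@>>>\Z@>>>0\\
@. @| @VVV @VV{1\mapsto e(s)}V\\
0@>>>U@>>>C^{3}@>>>Z@>>>0.
\end{CD}
\]
Since $e(s)$ is invariant and non-zero, $G_{p}$ acts trivially on $Z\iso\Z_{p}$. By Lemma \ref{le-local}, the composite
\[
   \Z/|G_{p}|=\widehat{H}^{0}(G_{p},\Z)\to\widehat{H}^{0}(G_{p},Z)\to H^{1}(G_{p},U)
\]
is an isomorphism. So the first map is injective, and $e(s)$ is a generator of $Z$. The cokernel of the injection $\widetilde{U}\to C^{3}$ is then $\Z_{p}/\Z$, which is uniquely $p$-divisible. Hence $\widehat{H}^{*}(G_{p},C^{3})=\widehat{H}^{*}(G_{p},\widetilde{U})=0$.

Let $n=1$. Then $p=2$ and $G_{0}=G_{p}=\{\pm1\}$, which acts on $Z$ by the sign. The Tate cohomology of $Z$ is $\Z/2$ in odd degrees and zero in even degrees, and by Lemma \ref{le-local} the same is true of $U$. Choose $x$ so that $1+x$ is an isomorphism $\Gamma\to\Gmh$. The generator of $H^{1}(G_{0},U)$ given by \eqref{eq-ord} is represented by
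\[
   [-1](x)/x=(1+x)^{-1},
\]
which lies in $Z$. So $Z\to U$ is an isomorphism on Tate cohomology. Both assertions about $C^{2}=U/Z$ follow, since $Z^{G_{0}}=0$.
\end{proof}

\part{Equivariant orientations}\label{part:descent}

\section{Descent for orientations}

Let $R^{i}=C(\Pi^{i},\kbar)$. The schemes $\spec R^{\bullet}$ form the \v{C}ech nerve of the cover $\spec\kbar\to[\spec k/G]$, and $\Gamma$ is a formal group over this quotient stack. So $\E(R^{\bullet})$ is a cosimplicial $\einfty$ ring. The functor $\E(-)$ preserves finite products and satisfies faithfully flat descent, as one checks after smashing with the finite $\E$-module $\K$. Comparing the covers $\spec\kbar$ and $\spec k$ of the stack, we get
\begin{equation}\label{eq-tot}
    \E^{hG}\simeq\Tot\E(R^{\bullet}).
\end{equation}

For an affine scheme $P$ over $\kbar$, give $P(\kbar)$ the coarsest topology in which regular functions are locally constant. Then $P(R^{i})$ is the set of continuous maps $\Pi^{i}\to P(\kbar)$. The cohomology of the cosimplicial group $F_{j}(R^{\bullet})$ is thus the continuous cochain cohomology $H^{*}(\Pi,F_{j})$. The sequences of Proposition \ref{pr-groups} are exact on each $R^{i}$, so they give long exact sequences in cohomology.

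Put $\overline{\Pi}=\Pi/G_{0}=\Gal(\kbar/k^{G})$.

\begin{Lemma}\label{le-galois}
\begin{enumerate}
\item Let $P$ be $U$, $Z$, or $C^{m}$. If $H^{i}(G_{0},P(\kbar))=0$ for $i>0$, then $H^{*}(\Pi,P)=H^{*}(\overline{\Pi},P^{G_{0}})$.
\item $H^{i}(\overline{\Pi},U^{G_{0}})=0$ for $i\geq1$.
\item If $Z'$ is a closed subgroup of $Z^{G_{0}}$, then $H^{i}(\overline{\Pi},Z')=0$ for $i\geq2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The cochain complex of $G_{0}$ with coefficients in $P$ is a complex of affine group schemes over $\kbar$. By Lemma \ref{le-lift}, the hypothesis of (1) implies that $H^{i}(G_{0},P(C(S,\kbar)))=0$ for $i>0$ and every profinite $S$. The Hochschild-Serre double complex of continuous cochains then gives (1).

We have $\kbar[\![x]\!]^{G_{0}}=\kbar[\![y]\!]$ for some $y$. So $U^{G_{0}}=1+y\kbar[\![y]\!]$ is complete for a filtration whose quotients are semilinear representations of $\overline{\Pi}$ over $\kbar$, and these have no higher cohomology. The group $Z'$ is complete for a filtration with quotients of order at most $p$, and the Galois group of a field of characteristic $p$ has $p$-cohomological dimension at most $1$ \cite[II, \S2.2]{SerreGC}. Parts (2) and (3) follow by successive approximation of cochains.
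\end{proof}

\begin{Proposition}\label{pr-vanish}
Suppose that $|G_{0}|$ is prime to $p$, or that $n\leq2$ and $m>n$. Then $H^{i}(\Pi,F_{j})=0$ for all $i\geq2$ and $j\geq2m$.
\end{Proposition}

\begin{proof}
If $|G_{0}|$ is prime to $p$, then Lemma \ref{le-galois} gives $H^{i}(\Pi,U)=0$ for $i\geq1$ and $H^{i}(\Pi,Z)=0$ for $i\geq2$. The result follows from Proposition \ref{pr-groups}.

Otherwise $F_{j}$ is zero or $C^{n+1}$. By Proposition \ref{pr-trivial} and Lemma \ref{le-galois}(1), we must compute the cohomology of $\overline{\Pi}$ with coefficients in $(C^{n+1})^{G_{0}}$. For $n=1$ this group is $U^{G_{0}}$. For $n=2$ it is, by \eqref{eq-C3}, an extension of a closed subgroup of $Z^{G_{0}}$ by $U^{G_{0}}$. Lemma \ref{le-lift} shows that these descriptions remain valid for continuous cochains, and parts (2) and (3) of Lemma \ref{le-galois} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
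The description of the target for $m\leq3$ is Corollary \ref{co-test}; the map $g\mapsto s_{g}\bmod\mm$ is visibly equivariant.

If the target of \eqref{eq-forget} is empty, then so is the source. Otherwise an element $g$ of the target gives a $G$-invariant element $s_{g}\bmod\mm$ of $\cS^{m}(k)$. By Corollary \ref{co-wild}, the hypothesis of Proposition \ref{pr-vanish} holds.

Let $Y^{\bullet}=\einfty(\MU{2m},\E(R^{\bullet}))$. By \eqref{eq-tot} its totalization is $\einfty(\MU{2m},\E^{hG})$. By Corollary \ref{co-test} we have $\pi_{0}Y^{i}=\hinfty(\MU{2m},\E(R^{i}))$, and by Theorem \ref{th-cofree} an element of this set is determined by its values at the points of $\Pi^{i}$. The same theorem shows that the $\hinfty$ maps to $\E(\kbar)$ fixed by $\Gal(\kbar/k)$ are the $\hinfty$ maps to $\E$. Therefore
\[
   \pi^{0}\pi_{0}Y^{\bullet}=\hinfty(\MU{2m},\E(\kbar))^{\Pi}=\hinfty(\MU{2m},\E)^{G}.
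\]

The cosimplicial space $Y^{\bullet}$ is a torsor for a cosimplicial infinite loop space, whose homotopy groups are $F_{2m+t}(R^{\bullet})$. By \cite{Bo89}, the obstructions to lifting an element of $\pi^{0}\pi_{0}Y^{\bullet}$ to $\Tot Y^{\bullet}$ lie in the groups $H^{t+1}(\Pi,F_{2m+t})$ for $t\geq1$. These vanish by Proposition \ref{pr-vanish}, so \eqref{eq-forget} is surjective.

The homotopy spectral sequence is concentrated in cohomological degrees $0$ and $1$, so it collapses and converges completely. Hence the fibers of \eqref{eq-forget} are torsors for $H^{1}(\Pi,F_{2m+1})$. By Proposition \ref{pr-groups}, the group $F_{2m+1}$ is $Z$ if $n$ is odd and $3\leq n\leq2m-3$, and it is zero otherwise.
\end{proof}

The spectral sequence also computes the higher homotopy groups. At any base point and for $t\geq1$, there is an exact sequence
\begin{equation}\label{eq-higher}
   0\to H^{1}(\Pi,F_{2m+t+1})\to\pi_{t}\einfty(\MU{2m},\E^{hG})\to F_{2m+t}(\kbar)^{\Pi}\to0 .
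\end{equation}

\begin{Example}
The exceptional case of Theorem \ref{th-main} does occur. Let $n=m=3$, let $G=1$, and let $k$ be finite with Frobenius $\phi$. Then $H^{1}(\Pi,\Z_{p}(\chi))=\Z_{p}/(\chi(\phi)-1)$. This group is non-zero after $k$ is replaced by its extension of degree $p-1$. Over such a field, every $\hinfty$ map $\MU{6}\to\E$ has more than one $\einfty$ refinement.
\end{Example}

\section{The necessary condition is sufficient}

\begin{proof}[Proof of Theorem \ref{th-exist}]
Clearly (2) implies (1).

Assume (1), and suppose that $p$ divides $|G_{0}|$. We get a $G$-invariant ring map $\MU{2m}\to\E$, and so a $\Pi$-invariant element of $\cS^{m}(\kbar)$. By Corollary \ref{co-wild} we have $n\leq2$ and $m>n$. It remains to see that $\chi$ is trivial if $n=2$. For $j\geq3$, the fiber $K(\Z,2j-1)$ of $\BU{2j+2}\to\BU{2j}$ is $K(2)$-acyclic. So $\MU{2m}\to\MU{6}$ is a $K(2)$-equivalence, and we may take $m=3$. If $s\in\cS^{3}(\kbar)$ is fixed by $\Pi$, then $e(s)\in\Z_{p}(\chi)$ is fixed by $\Pi$, and it is non-zero by \eqref{eq-e}. Hence $\chi$ is trivial.

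Assume (3). By Theorem \ref{th-main} and restriction to higher connective covers, it is enough to find a $\Pi$-invariant element of $\cS^{m}(\kbar)$, where $m=1$, $2$, or $3$ in case (a), (b), or (c). Given any $s\in\cS^{m}(\kbar)$, we must show that the continuous cocycle $\gamma\mapsto\gamma s/s$ is a coboundary.

In case (a) we have $H^{1}(\Pi,U)=0$. In the other cases we may therefore suppose that $p$ divides $|G_{0}|$. In case (b), Proposition \ref{pr-trivial} and Lemma \ref{le-galois} give $H^{1}(\Pi,C^{2})=H^{1}(\overline{\Pi},U^{G_{0}})=0$. In case (c) we have $H^{1}(G_{0},C^{3})=0$, so we may choose $s$ to be fixed by $G_{0}$. The cocycle then factors through $\overline{\Pi}$ and takes values in $(C^{3})^{G_{0}}$. Since $\chi$ is trivial we have $e(\gamma s)=e(s)$, so the values lie in $U^{G_{0}}$. By Lemma \ref{le-galois}(2), the cocycle is a coboundary.
\end{proof}

\section{The sigma orientation}

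\begin{proof}[Proof of Corollary \ref{co-sigma}]
The group $G$ acts faithfully on $(k,\widehat{C}_{0})$, and the first assertion is the case $n=2$, $m=3$ of Theorem \ref{th-main}. The sigma orientation is $\hinfty$ by the main theorem of \cite{AHS04}. Its reduction is the restriction to $\widehat{C}_{0}$ of the unique cubical structure on $\I_{C_{0}}(0)$, which is $G$-invariant. So $\sigma$ is an element of the target of \eqref{eq-forget}, and it has exactly one preimage.
\end{proof}

If $k$ is algebraically closed and $G\subseteq\Aut(C_{0}/k)$, then \eqref{eq-higher} shows that each component of $\einfty(\MU{6},\E^{hG})$ has no odd homotopy, and has homotopy group $C^{3}(k)^{G}$ in every positive even degree.

\begin{Remark}
Theorem \ref{th-main} is false for general Thom spectra. Take $k=\mathbb{F}_{2}$, $\Gamma=\Gmh$, and $G=\{\pm1\}$, and replace $\MU{2m}$ by $\Sigma^{\infty}_{+}\Omega^{\infty}S^{4}\simeq\PP S^{4}$. The map \eqref{eq-forget} becomes $\pi_{4}KO^{\wedge}_{2}\to\pi_{4}KU^{\wedge}_{2}$, which is not surjective. We make no claim about the corresponding statement for $MO\langle8\rangle$.
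\end{Remark}

\appendix

\section{Spectral sequences of Hopf algebras}

We prove the result used in Lemma \ref{le-inj}. The idea that parity controls the differentials in such a spectral sequence comes from Moore and Smith \cite{MS} and from Bousfield's work on infinite loop spaces \cite{Bo96}. We give a direct argument which allows for the twisted symmetry of $\cV$.

Let $T=\bigoplus_{s\geq0}T_{s}$ be a graded bicommutative Hopf algebra in $\cV$ with $T_{0}=k$. We call $s$ the \emph{degree}; the words \emph{even} and \emph{odd} refer to the grading in $\cV$. The coproduct is $\psi$ and the reduced coproduct is $\bar{\psi}$. The degreewise dual $T^{*}$ is a Hopf algebra for the completed tensor product, which we still write as $\otimes$. In a bar complex, $[a_{1}|\dotsb|a_{s}]$ has degree $s$ and parity $s+\sum|a_{i}|$.

\begin{Proposition}\label{pr-hopf}
Let $H$ be a bicommutative Hopf algebra in $\cV$. Let $(T^{r},d^{r})_{r\geq2}$ be a spectral sequence of Hopf algebras in $\cV$, with $T^{2}=\Tor^{H}(k,k)$ and with $d^{r}$ odd of degree $-r$. Then in each $T^{r}$, every odd element of degree at least $2$ is decomposable.
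\end{Proposition}

For $r\geq2$, say that $T$ is \emph{$r$-good} if
\begin{enumerate}
\item[(i)] $T$ has no non-zero odd primitive of degree at least $2$;
\item[(ii)] $T^{*}$ has no non-zero odd primitive of degree at least $2$;
\item[(iii)] $z^{p}\neq0$ for every non-zero primitive $z\in T^{*}$ of degree greater than $r$.
\end{enumerate}
Condition (ii) is the conclusion we want, so the Proposition follows from Lemmas \ref{le-start} and \ref{le-step} below. Both use the following observation.

\begin{Lemma}\label{le-bider}
Suppose that $T$ satisfies \textup{(i)} and \textup{(ii)}. Let $\delta$ be an odd map of negative degree which is both a derivation and a coderivation. If the component of $\delta$ with values in $T_{1}$ is zero, then $\delta=0$.
\end{Lemma}

\begin{proof}
A coderivation has no component in $T_{0}$. In the lowest degree in which $\delta$ is non-zero, it kills decomposables, and hence all odd elements. So it takes values in the odd primitives of some degree at least $2$, and these are zero.
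\end{proof}

\begin{Lemma}\label{le-start}
$\Tor^{H}(k,k)$ is $2$-good.
\end{Lemma}

\begin{proof}
Every finite subset of $H$ lies in a finite-dimensional graded subcoalgebra stable under $Q$. So $H$ is a filtered union of finitely generated sub-bialgebras in $\cV$. The three conditions pass to filtered colimits, and we may assume that $H$ is a finitely generated bialgebra.

Let $I$ be the augmentation ideal. Assign the weights $4$, $5$, $6$, $7$ to the elements of
\[
   I_{\mathrm{even}},\quad I_{\mathrm{odd}},\quad QI_{\mathrm{odd}},\quad QI_{\mathrm{even}}
\]
respectively, and let $W^{j}$ be spanned by the products of total weight at least $j$. This is a filtration of bialgebras with $W^{8}=I^{2}$, and $Q$ raises it strictly. Hence $\operatorname{gr}H$ is a connected graded commutative Hopf algebra in the ordinary sense, whose parity is the weight modulo $2$, and whose space of indecomposables has the dimension of $I/I^{2}$. By Borel's theorem \cite[7.11]{MM}, it is a tensor product of monogenic algebras which are exterior, polynomial, or truncated at a power of $p$.

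The standard computation for monogenic algebras shows that the dual of $\Tor^{\operatorname{gr}H}(k,k)$ is a tensor product of exterior algebras on primitives of degree $1$ and polynomial algebras on primitives of degree $1$ or $2$. The polynomial generators are even, except possibly those of degree $1$ when $p=2$. Its primitives of degree at least $2$ are linear combinations of generators of degree $2$ and iterated $p$-th powers of polynomial generators. So $\Tor^{\operatorname{gr}H}(k,k)$ is $2$-good.

The filtration of the bar complex gives a spectral sequence of Hopf algebras
\[
    \Tor^{\operatorname{gr}H}(k,k)\Longrightarrow\Tor^{H}(k,k).
\]
To see that it converges, note that the Rees algebra of the filtration is a finitely generated commutative $k[t]$-algebra in $\cV$. It is finite over a finitely generated central subalgebra; for $p=2$, use the elements $a^{2}$ and $Qa$. It is therefore Noetherian, and the homology of the Rees complex is finitely generated over $k[t]$ in each degree.

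The differentials are odd and have degree $-1$. In degree $1$, both the initial term and the abutment have the dimension of $I/I^{2}$, so no differential has a component in degree $1$. By Lemma \ref{le-bider}, the spectral sequence collapses. Thus $\Tor^{H}(k,k)$ and its dual are filtered, finitely in each degree, with associated graded objects as described above. The leading term of a primitive is primitive, and (i)--(iii) follow.
\end{proof}

\begin{Lemma}\label{le-step}
Let $T$ be $r$-good, and let $d$ be an odd differential of degree $-r$ which commutes with $Q$ and is a derivation and a coderivation. Then the homology of $(T,d)$ is $(r+1)$-good.
\end{Lemma}

\begin{proof}
\emph{The differential.} Let $B=d(T_{r+1})\subseteq T_{1}$. The map $d$ kills the decomposables of degree $r+1$, and hence all odd elements of that degree. So $B$ is odd and $QB=0$. Choose a basis $\{b_{i}\}$ of $B$, and write $dx=\sum z_{i}(x)b_{i}$ for $x\in T_{r+1}$. The $z_{i}\in T^{*}$ are even primitives killed by $Q$, so the maps $\partial_{i}=(z_{i}\otimes1)\psi$ are commuting derivations. Each $b_{i}\partial_{i}$ is a derivation and a coderivation, and Lemma \ref{le-bider} gives
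\[
     d=\sum b_{i}\partial_{i}.
\]

Let $\Phi$ be the divided power algebra on a copy of $B$ which is even and of degree $r+1$, with $Q=0$. Thus $\Phi^{*}$ is the ring of homogeneous formal series in the $z_{i}$. The $z_{i}$ define a map of Hopf algebras $T\to\Phi$. As $k$ is perfect, every non-zero primitive of $\Phi^{*}$ is a $p^{j}$-th power of a non-zero element of degree $r+1$, and by (iii) its image in $T^{*}$ is non-zero. So $T\to\Phi$ is surjective on indecomposables, and hence surjective.

We have $b_{i}^{2}=0$. For odd $p$ this is automatic. For $p=2$, apply $0=d^{2}=\sum b_{i}^{2}\partial_{i}^{2}$ to a lift of the second divided power of the $i$-th generator of $\Phi$. So the exterior algebra $\Lambda$ on $B$ maps to $T$. This map is injective, because it is injective on primitives.

\emph{The homology.} Let $T'=T/BT$, and let $T''\subseteq T'$ be the algebra of coinvariants for the coaction of $\Phi$. Since $Q$ vanishes on $\Lambda$ and $\Phi$, the twisted symmetry does not enter into the $\Lambda$-module coalgebra structure of $T$ or the $\Phi$-comodule algebra structure of $T'$. So \cite[4.4, 4.7]{MM} apply, and give
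\begin{equation}\label{eq-split}
    T\iso\Lambda\otimes T',\qquad T'\iso\Phi\otimes T''.
\end{equation}
The first is an isomorphism of $\Lambda$-modules and $T'$-comodules, and the second of $\Phi$-comodules and $T''$-modules. Filter $T$ by powers of the ideal $BT$. The associated graded complex is $\Lambda\otimes\Phi\otimes T''$, with the Koszul differential on $\Lambda\otimes\Phi$, and its homology is $T''$. Hence the chain map $(T,d)\to(T',0)$ identifies the homology of $T$ with $T''$, as a Hopf algebra.

\emph{Lifting primitives.} Let $N\subseteq M\xrightarrow{\pi}\overline{M}$ be either of the extensions
\[
   \Lambda\subseteq T\to T',\qquad \Phi^{*}\subseteq T'^{*}\to T''^{*}.
\]
By \eqref{eq-split}, $M\iso N\otimes\overline{M}$ as an $\overline{M}$-comodule. So the coinvariants are $N$, and every primitive $w\in\overline{M}$ has a lift $\tilde{w}$ of the same degree and parity with
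\begin{equation}\label{eq-lift}
    (1\otimes\pi)\psi\tilde{w}=\tilde{w}\otimes1+1\otimes w .
\end{equation}
Coassociativity shows that $c=\bar{\psi}\tilde{w}$ lies in $M\otimes N$. Since $QN=0$, cocommutativity then shows that $c\in N\otimes N$.

\emph{Condition \textup{(i)}.} It is enough to prove it for $T'$. Let $w\in T'$ be an odd primitive of degree at least $2$. Then $c$ is an odd $2$-cocycle in the cobar complex of $\Lambda$. The second cohomology of this complex is $\operatorname{Sym}^{2}$ of a copy of $B$, represented by even cocycles. So $c=\bar{\psi}h$ with $h\in\Lambda$ odd. Then $\tilde{w}-h$ is an odd primitive of $T$, and hence is zero. Therefore $w=0$.

\emph{Condition \textup{(ii)}.} Let $w\in T''^{*}$ be an odd primitive of degree at least $2$. Then $c=0$, because $\Phi^{*}$ is even. So $\tilde{w}$ is an odd primitive of $T'^{*}\subseteq T^{*}$, and $w=0$.

\emph{Condition \textup{(iii)}.} Let $w\in T''^{*}$ be a primitive of degree greater than $r+1$ with $w^{p}=0$. It is even. The element $Q\tilde{w}$ is an odd primitive of $T^{*}$, and so is zero. Hence $\tilde{w}$ is central, and
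\[
    \bar{\psi}(\tilde{w}^{p})=c^{p}.
\]
By \eqref{eq-lift}, the element $\tilde{w}^{p}$ is coinvariant. So it is a homogeneous series $g(z)\in\Phi^{*}$ of degree greater than $1$ in the $z_{i}$, and
\[
    g(z+z')-g(z)-g(z')=c^{p}.
\]
Differentiating with respect to $z_{i}'$ at $z'=0$ shows that all partial derivatives of $g$ vanish. Thus $g=h^{p}$ with $h\in\Phi^{*}$. The ring $\Phi^{*}\otimes\Phi^{*}$ is reduced, so $c=\bar{\psi}h$. Then $\tilde{w}-h$ is a primitive of $T^{*}$ whose $p$-th power is zero. It vanishes by (iii) for $T$, and therefore $w=0$.
\end{proof}

\end{document}
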